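# The Hamming Distance Hierarchy Is Strict at Every Level

Claude

*Autonomous unpublished manuscript*

## Abstract

We study deterministic communication protocols that may query an oracle for a problem of constant randomized cost. The basic such problem is $\mathrm{HD}_k$, which asks whether two $n$-bit strings differ in at most $k$ positions. Fang, Hambardzumyan, Harms and Hatami (STOC 2024) proved that $\mathrm{HD}_{k+1}$ cannot be computed with $O(1)$ queries to $\mathrm{HD}_k$ when $k=1$, and for infinitely many other, unspecified, values of $k$.

Our main result is that for every fixed $k\ge1$, computing $\mathrm{HD}_{k+1}$ takes $(1+o(1))\log\log n$ queries to $\mathrm{HD}_k$. The lower bound holds even for the stronger oracle that tests whether the difference of two matrices over a fixed finite field has rank at most $k$. So the Hamming distance hierarchy and the rank hierarchy are both strict at every level.

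We then consider general oracles. Against any stable oracle of VC dimension $d$, the problem $\mathrm{HD}_{d+1}$ needs $(1-o(1))\log\log n$ queries. Without stability, $\mathrm{HD}_{2d}$ still needs unboundedly many. Hence the only oracles that are hard for constant-cost communication are those that solve every problem with one query.

**Keywords:** communication complexity, oracle protocol, Hamming distance, matrix rank, sunflower, VC dimension

## 1 Introduction

Shared randomness lets two parties solve some problems with an amount of communication that does not depend on the length of their inputs. Equality is the standard example. More generally, for constant $k$ they can decide whether two strings are within Hamming distance $k$, a problem denoted $\mathrm{HD}_k$ [HSZZ06]. Over a fixed finite field, they can even decide whether the difference of two matrices has rank at most $k$, a problem denoted $\mathrm{Rank}_k$ [SS24]. The class of all such *constant-cost* problems has been studied intensively in recent years; see the survey [HH24].

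These problems are compared by means of oracles. One problem *reduces* to another if a deterministic protocol solves the first with $O(1)$ queries, of any size, to the second. Hambardzumyan, Hatami and Hatami [HHH23] and Harms, Wild and Zamaraev [HWZ22] showed that $\mathrm{HD}_1$ does not reduce to Equality, which is $\mathrm{HD}_0$. The number of queries needed is $\Theta(\log n)$ [HHH23].

Fang, Hambardzumyan, Harms and Hatami [FHHH24] went on to prove that there is no complete constant-cost problem. They showed that for every *stable* oracle, meaning one without large Greater-Than submatrices, some $\mathrm{HD}_k$ does not reduce to it. They also showed that $\mathrm{HD}_{k+1}$ does not reduce to $\mathrm{HD}_k$ for $k=1$ and for infinitely many $k$. Later work found constant-cost problems that reduce to no $\mathrm{HD}_k$ [FGHH25]. One of these is $\mathrm{Rank}_1$ over $\mathbb F_2$, which needs polynomially many queries [GHR25].

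In this paper we return to the hierarchy $\mathrm{HD}_0,\mathrm{HD}_1,\mathrm{HD}_2,\dots$ itself. To our knowledge, two basic questions about it have remained open:

- *Is every level strict?* Beyond $k=1$, the theorem of [FHHH24] does not say which levels are.
- *How many queries separate consecutive levels?* The proof in [FHHH24] applies the hypergraph Ramsey theorem repeatedly, and its conclusion is a bound of $\omega(1)$. The $\gamma_2$-norm, which underlies the quantitative bounds of [HHH23, GHR25], does not separate $\mathrm{HD}_k$ from $\mathrm{HD}_1$.

Our first results answer both questions.

- For every fixed $k\ge1$, the number of $\mathrm{HD}_k$ queries needed to compute $\mathrm{HD}_{k+1}$ on $n$ bits is $\log\log n\pm O(\log\log\log n)$. The upper bound is a standard binary search (Theorem 3.1).
- The lower bound holds even with a $\mathrm{Rank}_k$ oracle over any fixed finite field. This is our main result (Theorem 3.5). It implies that the rank hierarchy is also strict at every level.

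We then strengthen the theorem that there is no complete problem.

- If an oracle is stable and has VC dimension $d$, then $\mathrm{HD}_k$ needs $(1-o(1))\log\log n$ queries for every $k>d$ (Theorem 4.2). This is tight up to a constant factor whenever $\mathrm{HD}_1$ reduces to the oracle.
- If an oracle has VC dimension at most $d$, stable or not, then $\mathrm{HD}_{2d}$ does not reduce to it (Theorem 4.3). Finiteness of the VC dimension is necessary for any such statement.

All the lower bounds use one family of inputs. One player holds a word over a large alphabet, and the other holds the same word with a few letters erased. For the main theorem we find, at each position, a change of letter that the protocol overlooks whenever that position is erased. Repeated pigeonholing then yields $k+2$ positions whose changes act alike on every query. We show that a rank-$k$ query that overlooks $k+1$ of these changes must also overlook the last. The last change is at a position that was not erased, so the protocol errs.

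Several ingredients have precedents. Restricting inputs until queries become symmetric is the strategy of [FHHH24], and [FGHH25] analyse Hamming distance queries through sunflowers [ER60]. Reshef and Vadhan [RV13] use repeated pigeonholing, at single-exponential cost, to find input positions that a small-space algorithm treats alike. Section 4 uses the good sets of Malliaris and Shelah [MS14] and the argument of Shelah's cube lemma [She88].

## 2 Preliminaries

Logarithms are base 2. We set $\mathrm{HD}_k^n(x,y)=1$ if and only if $x,y\in\{0,1\}^n$ differ in at most $k$ positions. For matrices $A,B$ of the same dimensions over a field $\mathbb F$, we set $\mathrm{Rank}_k^{\mathbb F}(A,B)=1$ if and only if $\operatorname{rank}(A-B)\le k$.

**Definition 2.1 (Oracle Protocol).** An *oracle* $\mathcal Q$ is a set of Boolean matrices. A *$\mathcal Q$-protocol* is a binary tree whose leaves are labelled by outputs. Each inner node $v$ carries a *query*
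$$Q_v(x,y)=Q(a_v(x),b_v(y)),$$
where $Q\in\mathcal Q$ and the maps $a_v,b_v$ are arbitrary. The answer to the query determines the next node. We write $\mathsf D^{\mathcal Q}(P)$ for the least depth of a $\mathcal Q$-protocol that computes $P$.

As oracles, $\mathrm{HD}_k$ and $\mathrm{Rank}_k^{\mathbb F}$ include their instances of all sizes. By padding, an $\mathrm{HD}_j$ query is an $\mathrm{HD}_k$ query for $j\le k$, and likewise for rank. By writing strings as diagonal matrices, an $\mathrm{HD}_k$ query is a $\mathrm{Rank}_k^{\mathbb F}$ query.

For a leaf $\lambda$, let $\operatorname{path}(\lambda)$ be the set of inner nodes above it. A protocol of depth $q$ has at most $2^q$ leaves, and at most $q2^q$ pairs $(\lambda,v)$ with $v\in\operatorname{path}(\lambda)$.

**Definition 2.2 (VC and Littlestone Dimension).** A set of rows of a Boolean matrix is *shattered* if every 0/1 pattern on it occurs in some column. The *VC dimension* is the largest size of a shattered set.

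The *Littlestone dimension* of a nonempty set $\Omega$ of rows is the largest depth of a complete binary tree, with inner nodes labelled by columns, that has the following property. For every root-to-leaf path, some row of $\Omega$ has, in the columns along the path, entries equal to the turns that the path takes.

The dimensions of an oracle are the suprema over its matrices. An oracle is *stable* if its Littlestone dimension is finite.

Stability is equivalent to the absence of arbitrarily large Greater-Than submatrices [Hod97], so stable oracles have finite VC dimension. Every constant-cost problem is stable [HWZ22, FHHH24]. Deleting or duplicating rows and columns increases neither dimension, so queries inherit both bounds from their oracle.

**Lemma 2.3.** *Let $\Omega$ be a set of rows of Littlestone dimension $L$.*

(a) *If a column splits $\Omega$ into two nonempty parts, one of them has Littlestone dimension less than $L$.*

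(b) *On any $M$ columns, the rows of $\Omega$ show at most $(M+1)^L$ patterns.*

*Proof.* If (a) failed, joining trees for the two parts would give a tree of depth $L+1$. For (b), no $L+1$ columns show all patterns, since they too would give such a tree. The Sauer–Shelah lemma [Sau72] then bounds the number of patterns by $\sum_{i\le L}\binom Mi\le(M+1)^L$. ∎

We now describe the inputs used in the lower bounds.

**Definition 2.4 (Points, Lines and Flats).** A *point* is a word in $[m]^T$, and a *direction* is an element of $[T]$. The *line* through $x$ in direction $s$ is the set of points that agree with $x$ outside position $s$. An *$r$-flat* is a word in $([m]\cup\{*\})^T$ with exactly $r$ stars. It *contains* the points that agree with it at all unstarred positions. We write $x[S]$ for the flat obtained from $x$ by starring the positions in $S$.

The flat $x[S]$ contains the line through $x$ in direction $s$ exactly when $s\in S$. For $r,T\ge1$ with $T\ge2$, each point lies in at most $T^r$ of the $r$-flats, and each line lies in fewer than $T^r$.

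Encode a letter $i$ by the $i$-th unit vector of $\{0,1\}^m$, and a star by $0^m$. A point and an $r$-flat are then at Hamming distance $r+2c$, where $c$ is the number of unstarred positions at which they disagree. Padding with zeros gives the following.

**Lemma 2.5.** *If $n\ge mT$, then a protocol for $\mathrm{HD}_r^n$ accepts a point and an $r$-flat if and only if the flat contains the point.* ∎

**Lemma 2.6.** *Given at most $N$ functions on a finite set $\Omega$ and $0<\varepsilon<1$, there is $H\subseteq\Omega$ with $|H|\ge\varepsilon^N|\Omega|$ on which each function is either constant or takes every value fewer than $\varepsilon|H|$ times.*

*Proof.* While some nonconstant function takes one value on at least an $\varepsilon$ fraction of the current set, restrict to those elements. This happens at most once per function. ∎

## 3 A protocol and a lower bound

We first give a protocol that climbs one level of the hierarchy with about $\log\log n$ queries. We then show that no protocol does substantially better, even with a rank oracle.

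### 3.1 The protocol

The protocol is a form of the usual binary search for a differing bit [Nis93]. We include it to show that our lower bounds are sharp, and claim no novelty for it.

**Theorem 3.1.** *For all $k\ge1$ and $n\ge4$,*
$$\mathsf D^{\mathrm{HD}_k}(\mathrm{HD}_{k+1}^n)\le\log\log n+O(\log(k+1))
\quad\text{and}\quad
\mathsf D^{\mathrm{HD}_1}(\mathrm{HD}_k^n)=O(k\log\log n).$$

*Proof.* Index the positions by strings of length $L=\lceil\log n\rceil$, and let $z=x\oplus y$. For $0\le\ell\le L$, let $z^\ell\in\{0,1\}^{2^\ell}$ list, for each prefix of length $\ell$, the parity of $z$ over the positions with that prefix. This is a linear function of $z$, so one $\mathrm{HD}_1$ query decides whether its weight $|z^\ell|$ is at most 1.

The players first test whether $|z|\le1$, and accept if so. Otherwise $|z^0|\le1<|z^L|$, and $\lceil\log L\rceil$ further queries find an $\ell$ with $|z^{\ell-1}|\le1<|z^\ell|$. Since these two weights differ, some prefix of length $\ell-1$ has two extensions of odd parity. Splitting the positions by their $\ell$-th bit therefore cuts $z$ into two nonzero parts.

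With an $\mathrm{HD}_k$ oracle, $O(\log(k+1))$ more queries find the weight of each part, or show that it exceeds $k$. In the latter case $|z|\ge k+2$. This proves the first bound.

For the second bound, keep splitting parts of weight greater than 1. After $k$ splits there are $k+1$ nonzero parts, and the players reject. If the process ends sooner, they accept. ∎

### 3.2 The lower bound

Fix $k\ge1$ and a finite field $\mathbb F$ with $f$ elements. We write $\operatorname{col}M$ for the column space of $M$, and put $\operatorname{row}M=\operatorname{col}M^\top$. Our first lemma says when one low-rank perturbation of a matrix can be turned into another.

**Lemma 3.2.** *Let $E$ be an $a\times b$ matrix, and let $W\supseteq\operatorname{col}E$ and $Z\supseteq\operatorname{row}E$ be subspaces. Let $P,P'$ be $a\times\rho$ matrices and $R,R'$ be $b\times\rho$ matrices such that, for all $c\in\mathbb F^\rho$,*
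$$Pc\in W\ \Rightarrow\ P'c=Pc
\qquad\text{and}\qquad
Rc\in Z\ \Rightarrow\ R'c=Rc.$$
*Then there are square matrices $g$ and $h$, fixing $W$ and $Z$ pointwise respectively, with*
$$E+P'R'^\top=g\,(E+PR^\top)\,h^\top.$$
*In particular, $\operatorname{rank}(E+P'R'^\top)\le\operatorname{rank}(E+PR^\top)$.*

*Proof.* On $W+\operatorname{col}P$, define $g(u+Pc)=u+P'c$ for $u\in W$. This is well defined: if $u+Pc=0$, then $Pc\in W$, so $u+P'c=0$. Extend $g$ linearly to $\mathbb F^a$, and define $h$ in the same way. Then $gEh^\top=E$, $gP=P'$ and $hR=R'$. ∎

We will apply this lemma inside families of matrices of the following kind.

**Definition 3.3 (Scattered Family, Sunflower).** A family of matrices $(A_i)_{i\in G}$ is *scattered* if $\operatorname{rank}(A_i-A_j)>2k$ whenever $i\ne j$. It is a *sunflower* if we can write
$$A_i=C+P_iR_i^\top,$$
where $P_i$ and $R_i$ have $2k$ columns and, for every $c\in\mathbb F^{2k}$, each of the maps $i\mapsto P_ic$ and $i\mapsto R_ic$ is constant or injective.

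A member $i$ of a sunflower is *clear* of a pair of subspaces $(W,Z)$ if the following holds for every $c$. If $P_ic\in W$ then $j\mapsto P_jc$ is constant, and if $R_ic\in Z$ then $j\mapsto R_jc$ is constant.

An injective map sends at most $|W|$ members into $W$. So if $W$ and $Z$ have dimension at most $5k$, all but at most
$$\kappa:=2f^{7k}$$
members are clear of $(W,Z)$. In a scattered family, at most one member is within rank $k$ of any given matrix.

The next lemma is proved by repeated pigeonholing in Appendix A.

**Lemma 3.4.** *Let $p,q\ge1$ and $N=q(1+2f^{2k})+1$. Given at most $q$ families of matrices indexed by a common set of size at least $(Np)^N$, there is a set of $p$ indices on which each family is scattered or a sunflower.*

We can now prove our main result.

**Theorem 3.5.** *For every $k\ge1$ and every finite field $\mathbb F$,*
$$\mathsf D^{\mathrm{Rank}_k^{\mathbb F}}(\mathrm{HD}_{k+1}^n)\ \ge\ \log\log n-3\log\log\log n-O_{k,\mathbb F}(1).$$

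*Proof.* Fix a protocol of depth $q\ge1$. Its query at node $v$, on inputs $(y,w)$, asks whether $\operatorname{rank}(A_v(y)-B_v(w))\le k$.

Let $N$ be as in Lemma 3.4. Let $\sigma$ be one more than the number of triples $(\rho,I,J)$ in which $0\le\rho\le4k$ and $I,J$ are subspaces of $\mathbb F^\rho$. Put
$$K=2f^{4k}q2^q+1,\qquad T=\sigma^{q2^q}\,(Kf^{k+1})^K,$$
$$p=2^{q+1}q\kappa T^{k+2},\qquad m=2^{q+1}T\,(Np)^N.$$
Then $\log T$ and $\log p$ are $O(q^22^q)$, and $\log(mT)=O(q^32^q)$. We will show that $n<mT$. This gives $\log\log n\le q+3\log q+O(1)$, which implies the theorem.

Suppose that $n\ge mT$. Give the first player a point of $[m]^T$ and the second a $(k+1)$-flat. In the rest of this proof, every flat is a $(k+1)$-flat.

*Choosing the point.* For each leaf $\lambda$ and each line, apply Lemma 3.4 repeatedly to the families $(A_v(y))_y$ with $v\in\operatorname{path}(\lambda)$, where $y$ ranges over the line. This cuts the line into *groups* of $p$ points and fewer than $(Np)^N$ leftover points. For each group and each $v$, record one of the two alternatives of the lemma. In the sunflower case, also fix a representation $A_v(y)=C+P_yR_y^\top$.

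Call a point $y$ *bad for $(\lambda,s)$* if it is left over on its line in direction $s$, or if one of the following holds for some $v\in\operatorname{path}(\lambda)$ and some flat $w$ containing that line.

- The group of $y$ is scattered at $v$, and $\operatorname{rank}(A_v(y)-B_v(w))\le k$.
- The group of $y$ is a sunflower at $v$, the matrix $E=C-B_v(w)$ has rank at most $3k$, and $y$ is not clear of $(\operatorname{col}E,\operatorname{row}E)$.

Each group contains at most $qT^{k+1}\kappa$ bad points. So the fraction of points that are bad for $(\lambda,s)$ is less than
$$\frac{(Np)^N}{m}+\frac{qT^{k+1}\kappa}{p}=\frac1{2^qT}.$$
There are at most $2^qT$ pairs $(\lambda,s)$, so some point $x$ is bad for none of them. Fix this $x$.

*Choosing partners.* For each $(\lambda,s)$, choose a *partner* $x'=x^{\lambda,s}\ne x$ in the corresponding group of $x$. We require the following for every $v\in\operatorname{path}(\lambda)$ and every flat $w$ containing $x$.

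- If the group is scattered at $v$, then $\operatorname{rank}(A_v(x')-B_v(w))>k$.
- If the group is a sunflower at $v$ and $E=C-B_v(w)$ has rank at most $3k$, then $x'$ is clear of $(W,Z)$, where
$$W=\operatorname{col}E+\operatorname{col}P_x,\qquad Z=\operatorname{row}E+\operatorname{col}R_x.$$

The spaces $W$ and $Z$ have dimension at most $5k$. So at most $qT^{k+1}\kappa+1<p$ members of the group are excluded, and a partner exists.

For each $\lambda$, $v\in\operatorname{path}(\lambda)$ and $s$, let
$$M_s=A_v(x^{\lambda,s})-A_v(x),$$
suppressing the dependence on $\lambda$ and $v$. In the sunflower case $M_s=P_{x'}R_{x'}^\top-P_xR_x^\top$ has rank at most $4k$, and we put
$$U_s=\operatorname{col}M_s\cap\operatorname{col}P_x,\qquad V_s=\operatorname{row}M_s\cap\operatorname{col}R_x.$$
These two spaces do not depend on the second player's input.

**Claim 3.6.** *Fix $\lambda$, $v\in\operatorname{path}(\lambda)$ and $s$. Let $w=x[S]$ be a flat and let $\Delta=A_v(x)-B_v(w)$.*

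(i) *If $\operatorname{rank}\Delta>k$, then $\operatorname{rank}(\Delta+M_s)>k$.*

(ii) *If $\operatorname{rank}\Delta\le k$ and the group is a sunflower at $v$, then*
$$\operatorname{col}M_s\cap\operatorname{col}\Delta\subseteq U_s,\qquad \operatorname{row}M_s\cap\operatorname{row}\Delta\subseteq V_s.$$

(iii) *If $\operatorname{rank}\Delta\le k$ and $s\in S$, then the group is a sunflower at $v$, and*
$$\operatorname{rank}(\Delta+M_s)=\operatorname{rank}\Delta,\qquad U_s\subseteq\operatorname{col}\Delta,\qquad V_s\subseteq\operatorname{row}\Delta.$$

*Proof of the claim.* Suppose the group is scattered. Then (i) holds by the choice of $x'$. The hypothesis of (iii) cannot hold, because $x$ is not bad.

Now suppose the group is a sunflower, so that
$$\Delta=E+P_xR_x^\top,\qquad \Delta+M_s=E+P_{x'}R_{x'}^\top.$$
If $\operatorname{rank}E>3k$, both matrices have rank greater than $k$ and there is nothing more to prove. Otherwise $x'$ is clear of $(W,Z)$, and Lemma 3.2 gives
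$$\Delta=g\,(\Delta+M_s)\,h^\top \tag{3.1}$$
with $g$ fixing $W$ and $h$ fixing $Z$ pointwise. This proves (i). We prove the remaining statements for column spaces; row spaces are symmetric.

For (ii), note that $\operatorname{col}\Delta\subseteq W$. Any $u\in\operatorname{col}M_s$ has the form $P_{x'}c-P_xc'$. If also $u\in\operatorname{col}\Delta$, then $P_{x'}c\in W$. Since $x'$ is clear, $P_{x'}c=P_xc$. Thus $u\in\operatorname{col}P_x$, and so $u\in U_s$.

For (iii), the flat $w$ contains the line through $x$ in direction $s$. As $x$ is not bad, it is clear of $(\operatorname{col}E,\operatorname{row}E)$. Lemma 3.2 now gives $\operatorname{rank}(\Delta+M_s)\le\operatorname{rank}\Delta$. Together with (3.1), this shows that the two ranks are equal and that
$$g\big(\operatorname{col}(\Delta+M_s)\big)=\operatorname{col}\Delta.$$
Let $u\in U_s$. Then $u\in W$, so $u=gu$. Also $u\in\operatorname{col}M_s\subseteq\operatorname{col}(\Delta+M_s)+\operatorname{col}\Delta$, and $g$ maps both summands into $\operatorname{col}\Delta$. Hence $u\in\operatorname{col}\Delta$. ∎

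*Choosing the flat.* We assign each direction $s$ a *shape* for each pair $(\lambda,v)$. If the group is scattered, the shape is the word "scattered". Otherwise, factor $M_s=X_sY_s^\top$, where $X_s$ and $Y_s$ each have $\rho=\operatorname{rank}M_s$ columns. Thus $\operatorname{col}X_s=\operatorname{col}M_s$ and $\operatorname{col}Y_s=\operatorname{row}M_s$. The shape is then $(\rho,I,J)$, where
$$I=\{c:X_sc\in U_s\},\qquad J=\{c:Y_sc\in V_s\}.$$

There are at most $\sigma$ shapes. So on some set of at least $(Kf^{k+1})^K$ directions, the shape is constant for every $(\lambda,v)$. On this set, consider all the functions $s\mapsto X_sc$ and $s\mapsto Y_sc$, over all non-scattered pairs $(\lambda,v)$ and all $c\in\mathbb F^\rho$. There are at most $K-1$ of them. Apply Lemma 2.6 with $\varepsilon=1/(Kf^{k+1})$ to get a subset $H$ with $|H|\ge1/\varepsilon$.

We now pick $k+2$ distinct directions from $H$, one at a time, so that each function that is nonconstant on $H$ takes linearly independent values on them. At each step, such a function must avoid a span of at most $f^{k+1}$ vectors, which excludes fewer than $f^{k+1}\varepsilon|H|=|H|/K$ directions. The earlier picks exclude at most $k+1<|H|/K$ more. So a choice is always available.

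Let $t$ be one of the chosen directions and $S$ the set of the other $k+1$. Put $w=x[S]$.

*Obtaining the contradiction.* Let $\lambda$ be the leaf reached by $(x,w)$. We show that $(x^{\lambda,t},w)$ gives the same answer as $(x,w)$ at every $v\in\operatorname{path}(\lambda)$. Write $\Delta=A_v(x)-B_v(w)$, so that the two queries concern $\Delta$ and $\Delta+M_t$.

If $\operatorname{rank}\Delta>k$, we are done by Claim 3.6(i). So suppose that $\operatorname{rank}\Delta\le k$. By part (iii), the common shape for $(\lambda,v)$ is a triple $(\rho,I,J)$, and for every $c\in I$,
$$X_sc\in U_s\subseteq\operatorname{col}\Delta\qquad\text{for all }s\in S.$$
These are $k+1$ vectors in a space of dimension at most $k$, so they are dependent. Hence $s\mapsto X_sc$ is constant on $H$ for every $c\in I$. In the same way, $s\mapsto Y_sc$ is constant on $H$ for every $c\in J$.

Fix any $s\in S$. If $X_sc$ or $X_tc$ lies in $\operatorname{col}\Delta$, then part (ii) gives $c\in I$, and so $X_sc=X_tc$. Similarly, if $Y_sc$ or $Y_tc$ lies in $\operatorname{row}\Delta$, then $Y_sc=Y_tc$. Lemma 3.2 therefore applies in both directions, with the matrix $\Delta$ and the subspaces $\operatorname{col}\Delta$ and $\operatorname{row}\Delta$. Using part (iii) once more,
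$$\operatorname{rank}(\Delta+M_t)=\operatorname{rank}(\Delta+M_s)=\operatorname{rank}\Delta.$$

Thus $(x^{\lambda,t},w)$ also reaches $\lambda$. But $w$ contains $x$, and it does not contain $x^{\lambda,t}$ because $t\notin S$. This contradicts Lemma 2.5. ∎

Since $\mathrm{HD}_k$ queries are $\mathrm{Rank}_k^{\mathbb F}$ queries, Theorems 3.1 and 3.5 give the following.

**Corollary 3.7.** *For every fixed $k\ge1$ and finite field $\mathbb F$, both $\mathsf D^{\mathrm{HD}_k}(\mathrm{HD}_{k+1}^n)$ and $\mathsf D^{\mathrm{Rank}_k^{\mathbb F}}(\mathrm{HD}_{k+1}^n)$ equal $(1+o(1))\log\log n$. In particular, $\mathrm{HD}_{k+1}$ does not reduce to $\mathrm{HD}_k$, and $\mathrm{Rank}_{k+1}^{\mathbb F}$ does not reduce to $\mathrm{Rank}_k^{\mathbb F}$.*

Over $\mathbb F_2$, this determines all reductions among these problems. For $j,k\ge1$, the problem $\mathrm{HD}_j$ reduces to $\mathrm{HD}_k$, or to $\mathrm{Rank}_k$, exactly when $j\le k$. The same condition governs when $\mathrm{Rank}_j$ reduces to $\mathrm{Rank}_k$. By [GHR25], $\mathrm{Rank}_j$ never reduces to $\mathrm{HD}_k$.

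The lower bound also holds for the versions that ask whether the distance or rank is *exactly* a given value. Indeed, the proof uses only inputs at distances $k+1$ and $k+3$, and it preserves $\min(\operatorname{rank},k+1)$ at every query on the path.

## 4 Results for general oracles

We now drop the algebraic assumptions on the oracle. We first show that the $\log\log n$ bound persists for all stable oracles, including all constant-cost ones. We then show that a superconstant bound needs only finite VC dimension.

### 4.1 Stable oracles

The following lemma takes the place of the sunflower argument. It is a quantitative form of the principle that, under a stable relation, a suitably homogeneous set cannot be split evenly (compare [MS14]). The proof is in Appendix B.

**Lemma 4.1.** *Consider at most $N$ Boolean matrices with row set $[T]$, each of Littlestone dimension at most $L$ and VC dimension at most $d$. Let $p>d$ and suppose that*
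$$T\ge\big(N(2p)^{d+2}\big)^{NL+1}.$$
*Then there is a set $H$ of $p$ rows such that every column of every matrix is constant on all but at most $d$ rows of $H$.*

**Theorem 4.2.** *Let $\mathcal Q$ be a stable oracle of VC dimension $d$, and let $k>d$. Then*
$$\mathsf D^{\mathcal Q}(\mathrm{HD}_k^n)\ge\log\log n-3\log\log\log n-O_{k,\mathcal Q}(1).$$

*Proof.* Let $L\ge1$ bound the Littlestone dimension of $\mathcal Q$, and fix a protocol of depth $q\ge1$. Put
$$p=k+qd+1,\quad N=q2^q,\quad T=\big(N(2p)^{d+2}\big)^{NL+1},\quad m=2^{q+1}T^{kLq+1}.$$
Again $\log(mT)=O(q^32^q)$, so it suffices to rule out $n\ge mT$. Suppose that $n\ge mT$. Give the row player a point and the column player a $k$-flat.

*Choosing the point and its partners.* For a leaf $\lambda$ and a direction $s$, the *type* of a point $y$ is the table of all values $Q_v(y,w)$. Here $v$ ranges over $\operatorname{path}(\lambda)$, and $w$ ranges over the $k$-flats containing the line through $y$ in direction $s$.

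By Lemma 2.3(b), at most $T^{kLq}$ types occur on each line. So the fraction of points whose type is unique on their line is at most $T^{kLq}/m=1/(2^{q+1}T)$. By a union bound, there is a point $x$ that has, for every $(\lambda,s)$, a partner $x^{\lambda,s}\ne x$ of the same type on its line in direction $s$.

*Choosing the flat.* For each $(\lambda,v)$ with $v\in\operatorname{path}(\lambda)$, form the matrix whose entry in row $s$ and column $w$ is $Q_v(x^{\lambda,s},w)$. Apply Lemma 4.1 to these matrices to obtain $H$. Let $S$ be any $k$-subset of $H$, and put $w=x[S]$.

*Obtaining the contradiction.* Let $\lambda$ be the leaf reached by $(x,w)$, and let $v\in\operatorname{path}(\lambda)$. By the choice of partners,
$$Q_v(x^{\lambda,s},w)=Q_v(x,w)\qquad\text{for all }s\in S.$$
The left side is constant on all but at most $d$ directions $s\in H$. Since $|S|>d$, that constant is $Q_v(x,w)$.

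Over the whole path, at most $qd$ directions of $H$ are exceptions. As $|H\setminus S|=qd+1$, some $t\in H\setminus S$ is never one. Then $(x^{\lambda,t},w)$ reaches $\lambda$, contradicting Lemma 2.5. ∎

If $\mathrm{HD}_1$ reduces to $\mathcal Q$, Theorem 3.1 gives a matching upper bound. So for every such stable oracle, $\mathsf D^{\mathcal Q}(\mathrm{HD}_k^n)=\Theta(\log\log n)$ for all constants $k>d$.

### 4.2 Oracles of finite VC dimension

Many natural oracles are not stable, including Greater-Than and point–halfspace incidence in a fixed dimension. The next theorem covers them as well, at the cost of using Ramsey's theorem.

**Theorem 4.3.** *If $\mathcal Q$ has VC dimension at most $d$, where $d\ge1$, then $\mathsf D^{\mathcal Q}(\mathrm{HD}_{2d}^n)\to\infty$ as $n\to\infty$.*

*Proof.* Fix $q$. By Ramsey's theorem, choose $T$ so that every colouring of the $(2d+1)$-subsets of $[T]$ with $2^{q+1}$ colours has a monochromatic set of size $3d+1$. Define successively
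$$\gamma_i=2^q\Big(3^T\prod_{j<i}(m_j+1)\Big)^2,\qquad m_i=2^{\gamma_i}+1\qquad(i=1,\dots,T),$$
and let $m=\max_i m_i$. Suppose that a protocol of depth at most $q$ computes $\mathrm{HD}_{2d}^n$ for some $n\ge mT$. This time the row player holds a $2d$-flat $w$ and the column player holds a point $y$.

*Making erased letters irrelevant.* As in Shelah's cube lemma [She88], we choose distinct letters $a_i,b_i\in[m_i]$ for $i=T,T-1,\dots,1$ in turn. At step $i$, allow the letters $[m_j]$ at positions $j<i$ and the letters $\{a_j,b_j\}$ at positions $j>i$. There are at most $\gamma_i$ ways to choose a node $v$, an allowed flat $w$ with $w_i=*$, and allowed letters for $y$ outside position $i$. Since $m_i>2^{\gamma_i}$, two values $a_i,b_i$ of $y_i$ give the same answer $Q_v(w,y)$ for all these choices.

Let $y^J$ be the point with letter $b_i$ for $i\in J$ and $a_i$ elsewhere, and let $a=y^\emptyset$. Changing one starred position at a time shows that, for every node $v$ and every $2d$-set $S$,
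$$Q_v(a[S],y^J)=Q_v(a[S],y^{J\setminus S}). \tag{4.1}$$

*Finding a shattered set.* Take a $(2d+1)$-subset of $[T]$. Let $s$ be its median and $S$ the set of its other elements. The protocol accepts $(a[S],a)$ and rejects $(a[S],y^{\{s\}})$, so some node $v$ answers differently on these two inputs. Colour the subset by such a node $v$ and the bit $\beta=Q_v(a[S],a)$.

Let $s_1<\dots<s_{3d+1}$ be monochromatic, with colour $(v,\beta)$. Put $\Sigma=\{s_{d+1},\dots,s_{2d+1}\}$. For $d+1\le j\le2d+1$, let
$$S_j=\{s_{j-d},\dots,s_{j+d}\}\setminus\{s_j\}.$$
Then $S_j$ contains every element of $\Sigma$ except $s_j$. So for every $J\subseteq\Sigma$, equation (4.1) gives
$$Q_v(a[S_j],y^J)=\begin{cases}1-\beta&\text{if }s_j\in J,\\ \beta&\text{otherwise.}\end{cases}$$
The $d+1$ rows $a[S_j]$ are therefore shattered, a contradiction. ∎

An oracle of infinite VC dimension contains every finite Boolean matrix, up to duplication of columns, and so solves every problem with one query. By Theorem 4.3, these are the only oracles to which all constant-cost problems reduce.

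## 5 Future work

Our proof of Theorem 3.5 uses the fact that a subspace of bounded dimension has boundedly many vectors.

**Open Question 1.** Does $\mathrm{HD}_{k+1}$ reduce to $\mathrm{Rank}_k^{\mathbb F}$ for some $k$ and some infinite field $\mathbb F$?

For fixed $1\le j<k$, our results give $\mathsf D^{\mathrm{HD}_j}(\mathrm{HD}_k^n)=\Theta(\log\log n)$, but they determine the leading constant only when $k=j+1$.

**Open Question 2.** Does $\mathrm{HD}_k^n$ require $\Omega(k\log\log n)$ queries to $\mathrm{HD}_1$?

Finally, the bound in Theorem 4.3 grows very slowly, and we do not know whether this reflects a real advantage of unstable oracles.

**Open Question 3.** Is there an oracle of finite VC dimension with which every $\mathrm{HD}_k^n$ can be computed in $o(\log\log n)$ queries?

## A Proof of Lemma 3.4

**Lemma.** *Let $p,q\ge1$ and $N=q(1+2f^{2k})+1$. Given at most $q$ families of matrices indexed by a common set of size at least $(Np)^N$, there is a set of $p$ indices on which each family is scattered or a sunflower.*

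*Proof.* Let $\varepsilon=1/(Np)$. Initially no family is *centred*. Apply the following two steps for as long as either is possible.

1. Suppose that, for an uncentred family, some matrix $C$ satisfies $\operatorname{rank}(A_i-C)\le2k$ for at least an $\varepsilon$ fraction of the current indices. Restrict to those indices, fix factorizations $A_i-C=P_iR_i^\top$ with $2k$ columns, and call the family centred.
2. Suppose that, for a centred family, a nonconstant map $i\mapsto P_ic$ or $i\mapsto R_ic$ takes one value on at least an $\varepsilon$ fraction of the current indices. Restrict to those indices.

There are at most $q$ steps of the first kind and $2qf^{2k}$ of the second, so at most $N-1$ in all. The final index set $\Omega$ therefore has size at least $1/\varepsilon$.

Say that two indices *conflict* if they are equal, if their matrices in some uncentred family differ by rank at most $2k$, or if they agree under one of the nonconstant maps. There are at most $N$ such reasons. For a given index, each reason accounts for at most $\varepsilon|\Omega|$ indices. So each index conflicts with at most $|\Omega|/p$ indices, and we can greedily choose $p$ indices with no conflict between any two. On these, the uncentred families are scattered and the centred families are sunflowers. ∎

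## B Proof of Lemma 4.1

**Lemma.** *Consider at most $N$ Boolean matrices with row set $[T]$, each of Littlestone dimension at most $L$ and VC dimension at most $d$. Let $p>d$ and $T\ge(N(2p)^{d+2})^{NL+1}$. Then there is a set $H$ of $p$ rows such that every column of every matrix is constant on all but at most $d$ rows of $H$.*

*Proof.* Let $\varepsilon=1/(N(2p)^{d+2})$, and start with $\Omega=[T]$. Suppose that a column of some matrix takes each of the values 0 and 1 on at least $\varepsilon|\Omega|$ rows of $\Omega$. By Lemma 2.3(a), we can replace $\Omega$ by one of the two parts so that its Littlestone dimension in that matrix decreases. No dimension increases, so this happens at most $NL$ times.

At the end, $|\Omega|\ge1/\varepsilon$. Every column has a *majority value*, and it takes the other value on fewer than $\varepsilon|\Omega|$ rows of $\Omega$.

Draw $h_1,\dots,h_p$ independently and uniformly from $\Omega$. Fix a matrix, a bit $b$ and a set $I\subseteq[p]$ of size $d+1$. For $J\subseteq I$, let $c_J$ be the first column, if there is one, that has majority value $b$ and equals $1-b$ on every $h_j$ with $j\in J$. This column depends only on $(h_j)_{j\in J}$. So for each $i\in I\setminus J$,
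$$\Pr[\,c_J\text{ exists and equals }1-b\text{ on }h_i\,]\le\varepsilon.$$
There are $(d+1)2^d$ such events. If $c_I$ exists, then so does every $c_J$. If in addition none of the events occurs, the columns $c_J$ shatter the $d+1$ rows $h_i$ with $i\in I$, which is impossible. Hence
$$\Pr[\,c_I\text{ exists}\,]\le(d+1)2^d\varepsilon.$$

Summing over the matrix, $b$ and $I$, the probability that some column takes its minority value on more than $d$ of the samples is at most
$$2N\binom p{d+1}(d+1)2^d\varepsilon\le N(2p)^{d+1}\varepsilon\le\frac12.$$
The probability that two samples coincide is at most $\binom p2\varepsilon\le1/8$. So for some outcome, $H=\{h_1,\dots,h_p\}$ has the required properties. ∎
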